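# Topological obstructions to polynomial integrability in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolokoltsov proved in 1982 that no smooth metric on a closed surface of genus at least two has a geodesic flow that is integrable by integrals polynomial in the momenta. Bolsinov and Jovanović asked for an analogue in higher dimensions. We prove one. Suppose that a proper Hamiltonian on the cotangent bundle of a closed manifold $Q$ is integrable by integrals that are polynomial or rational in the momenta, with merely smooth coefficients. Then its flow has zero topological entropy, $\pi_1(Q)$ has subexponential growth, and $Q$ is rationally elliptic if $\pi_1(Q)$ is finite. There are two ingredients. First, Dahinden's sandwich argument shows that exponential growth of wrapped Floer homology forces positive entropy for every proper Hamiltonian, with no contact-type assumption. Second, all the entropy of a smooth integrable system is carried by the points where the integrals are dependent to infinite order.

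## 1. Introduction

### 1.1. The problem and previous results

Which closed manifolds $Q$ carry a Riemannian metric with completely integrable geodesic flow? The answer depends on the class of integrals.

*Real-analytic integrals.* Kozlov [Koz] excluded surfaces of genus at least two. Taimanov [T] proved that $\pi_1(Q)$ is virtually abelian. Paternain [P1] conjectured that the topological entropy vanishes. This was proved in October 2026 by Chen and Jiang [CJ] and by Liu, Liu and Zhang [LLZ]. The first paper also bounds the number of connecting geodesics polynomially. The second treats all analytic Liouville integrable flows on compact regular energy levels. Both require the Hamiltonian and the integrals to be analytic in all variables.

*Smooth integrals.* Here Taimanov's theorem and the entropy theorem both fail. Bolsinov and Taimanov [BT] found an integrable geodesic flow of positive entropy on a manifold whose fundamental group grows exponentially.

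*Integrals polynomial in the momenta, with smooth coefficients.* These are the Killing tensors, and most classical examples are of this kind. They need not be analytic: already the Liouville metrics $(f(x)+g(y))(dx^2+dy^2)$ contain arbitrary smooth functions. Kolokoltsov [Kol] excluded surfaces of genus at least two by constructing a holomorphic differential. Bolsinov and Jovanović [BJ1, Question 3.2] ask:

> Is there a multidimensional analog of Kolokol'tsov theorem? In other words, are there topological obstructions to polynomial integrability?

To my knowledge, all earlier results for non-analytic metrics in dimension at least three need further hypotheses. Examples are a tame singular set [T], nondegenerate singularities [P1], or the special quadratic integrals of geodesically equivalent metrics [KM]. Kruglikov and Matveev [KM] also record that vanishing of entropy is unknown for polynomial integrals. We settle both questions.

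### 1.2. Results

Everything is $C^\infty$ unless stated otherwise. A function or differential form is *flat* at a point if its Taylor series there is zero.

A *fraction* is a quotient $A/B$ of smooth functions with $B$ nowhere flat. It is defined on the open dense set $\{B\ne0\}$. Smooth functions are fractions, and so are quotients of analytic functions on a connected analytic manifold. On a symplectic manifold $(M^{2n},\omega)$, a fraction is an *integral* of $H$ if it Poisson commutes with $H$ on $\{B\neq0\}$.

A tuple $F=(F_1,\dots,F_m)$ of fractions $F_i=A_i/B$ is *complete* if $dF$ has rank $m$ somewhere, and $\ker dF$ is isotropic wherever $dF$ has rank $m$. For example, $n$ commuting functions that are independent at one point form a complete tuple. The case $m>n$ is noncommutative integrability. The *flat locus* $\operatorname{Fl}(F)$ is the closed set where the smooth form

$$\Omega_F=B^{2m}\,dF_1\wedge\dots\wedge dF_m=\bigwedge_{i=1}^m(B\,dA_i-A_i\,dB)$$

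is flat.

A Hamiltonian on $T^*Q$ is *rationally integrable* if it has a complete tuple of integrals in which $A_i$ and $B$ are polynomial in the momenta with smooth coefficients, and $B$ vanishes identically on no fibre. If $B=1$, it is *polynomially integrable*.

**Theorem 1.** *Let $Q$ be a closed connected $n$-manifold. Let $H:T^*Q\to\mathbb R$ be proper, for instance the kinetic energy of a smooth Riemannian metric. Suppose that $H$ is rationally integrable. Then:*

1. *The flow of $H$ has zero topological entropy on every energy level.*
2. *The group $\pi_1(Q)$ has subexponential growth. If it is finite, then $Q$ is rationally elliptic, that is, $\sum_{j\ge2}\dim(\pi_j(Q)\otimes\mathbb Q)<\infty$. In that case $\chi(Q)\ge0$ and $\dim H_*(Q;\mathbb Q)\le2^n$.*

There is no restriction on the degrees of the integrals or on their singularities. For $n=2$ we recover Kolokoltsov's theorem. For simply connected manifolds of dimensions four and five we obtain a classification, with integrability understood as above (so $m>n$ is allowed).

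**Corollary 2.** *A closed simply connected $5$-manifold has a smooth metric with polynomially integrable geodesic flow if and only if it is diffeomorphic to $S^5$, $S^2\times S^3$, the nontrivial $S^3$-bundle over $S^2$, or $SU(3)/SO(3)$. For closed simply connected $4$-manifolds, the homeomorphism types that occur are exactly $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$, $\mathbb{CP}^2\#\mathbb{CP}^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$.*

Theorem 1 comes from a lower and an upper bound on entropy. For the lower bound, let $\widehat W$ be the completion of a Liouville domain $W$, and let $W_R=\{r\le R\}$. Let $\Gamma$ be the exponential growth rate of the wrapped Floer homology of a pair of Lagrangians. The definitions are recalled in §2.1.

**Theorem 3.** *Let $G:\widehat W\to[0,1]$ vanish near $W$ and equal $1$ outside $W_R$. Then*

$$h_{\rm top}(\varphi^1_G|_{W_R})\ge\Gamma/R.$$

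*Consequently, if $\Gamma>0$, every proper Hamiltonian on $\widehat W$ has positive topological entropy on some energy level.*

Bounds of this kind were known for geodesic flows (see [P2]), fibrewise starshaped levels [MS], Reeb flows [AM] and positive contactomorphisms [D]. Theorem 3 imposes no convexity or contact-type condition on the levels.

**Theorem 4.** *Let $\varphi$ be a symplectomorphism of $M$ that preserves each member of a complete tuple $F$ of fractions. For every compact set $X$ with $\varphi(X)=X$,*

$$h_{\rm top}(\varphi|_X)=h_{\rm top}(\varphi|_{X\cap\operatorname{Fl}(F)}).$$

*In particular, the entropy is zero if $X\cap\operatorname{Fl}(F)=\emptyset$.*

Complete analytic tuples on a connected manifold have empty flat locus. So Theorem 4 extends the entropy theorems of [CJ, LLZ] to smooth systems, to integrals with poles, to noncommutative integrability, and to maps. It also explains why a flat integral has to appear in [BT].

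Together, Theorems 3 and 4 show that a connected $\widehat W$ with $\Gamma>0$ carries no proper analytic Liouville integrable system $F:\widehat W\to\mathbb R^n$ at all: apply them to $H=|F|^2$.

### 1.3. Sources of the ideas

The proof of Theorem 3 uses the two main devices of Dahinden [D]. The motion of the target Lagrangian is written into a time-dependent Hamiltonian, and that Hamiltonian is sandwiched between radial ones by monotone continuation. Sandwiching appears earlier in [MS]. Without a contact-type condition, the action of a chord no longer tells us where the chord lies. We overcome this by differentiating a sum of minimax values, in the spirit of Struwe [St]. The Crofton estimate is that of [CGG].

The proof of Theorem 4 has the same outline as the analytic proof in [LLZ]. One uses an ergodic form of Ziglin's lemma [Z], shows that leading terms have Lyapunov weight zero, and deduces that the tangential exponents vanish. The isotropy step is related to [MR]. In [LLZ] the integrals are expanded along a minimal analytic submanifold carrying the measure, using analytic stratification and the identity theorem. Neither tool is available here. We work instead with Taylor series at single points and with tangent spaces of an arbitrary compact set, and we also handle poles.

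The link with polynomial integrals is a unique continuation statement, Proposition 4.2.

## 2. Proper Hamiltonians have positive entropy

### 2.1. Background on Floer homology

Let $(W^{2n},\lambda)$ be a Liouville domain, with completion $\widehat W=W\cup(\partial W\times[1,\infty))$ and $\omega=d\lambda$. Extend the radial coordinate $r$ by $r=1$ on $W$. Our sign convention is $\omega(\cdot,X_K)=dK$.

Let $L_0,L_1\subset\widehat W$ be properly embedded Lagrangians, conical outside the interior of $W$, with $\lambda|_{L_i}=d\theta_i$ for compactly supported functions $\theta_i$. Put $C_0=\max|\theta_0|+\max|\theta_1|$. The set $\mathcal S$ of lengths of Reeb chords from $L_0\cap\partial W$ to $L_1\cap\partial W$ is nowhere dense.

A Hamiltonian $K:[0,1]\times\widehat W\to\mathbb R$ is *admissible of slope* $\sigma\in(0,\infty)\setminus\mathcal S$ if $K=\sigma r+\text{const}$ outside a compact set. Its *chords* are its trajectories $x:[0,1]\to\widehat W$ from $L_0$ to $L_1$. Their action is

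$$\mathcal A_K(x)=\int x^*\lambda-\int_0^1K(s,x(s))\,ds+\theta_0(x(0))-\theta_1(x(1)).$$

We call $K$ *nondegenerate* if $\varphi_K^1(L_0)$ is transverse to $L_1$. This can be achieved by a $C^\infty$-small perturbation supported in a fixed compact set.

We use the following standard facts for nondegenerate admissible Hamiltonians, with coefficients in $\mathbb Z/2$; see [AbS, AM] and [D, §2].

**(F1)** The chords of $K$ form a basis of a finite-dimensional complex. The chords of action less than $a$ span a subcomplex. The homologies are denoted $HF(K)$ and $HF^{<a}(K)$.

**(F2)** If the slope of $K$ is at most that of $K'$, there is a continuation map $HF(K)\to HF(K')$. These maps are compatible with composition. They are isomorphisms for equal slopes, and they are the identity if $K'-K$ is constant. If $K\le K'$, they lift to maps $HF^{<a}(K)\to HF^{<a}(K')$.

Wrapped Floer homology $HW$ is the direct limit of the groups $HF(K)$. For $K$ of slope $\sigma$, set

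$$\beta(\sigma)=\operatorname{rank}\big(HF(K)\to HW\big),\qquad \Gamma=\limsup_{\sigma\to\infty}\frac{\log^+\beta(\sigma)}{\sigma}.$$

**(F3)** Let $W$ be the unit codisc bundle of a closed Riemannian manifold $Q$, and let $L_i=T^*_{q_i}Q$ for two distinct nonconjugate points. Then $\beta(\sigma)$ is the rank of $H_*(\mathcal P^\sigma;\mathbb Z/2)\to H_*(\mathcal P;\mathbb Z/2)$. Here $\mathcal P$ is the space of paths from $q_0$ to $q_1$, and $\mathcal P^\sigma$ consists of those of length at most $\sigma$. This is the filtered Abbondandolo–Schwarz isomorphism [AS]; see also [MS, AM].

For nondegenerate $K$ of slope $\sigma$ and $1\le j\le\beta(\sigma)$, define

$$c_j(K)=\inf\{a:\operatorname{rank}(HF^{<a}(K)\to HW)\ge j\}.$$

Adding a constant $c$ to $K$ lowers all actions by $c$. So (F2) gives

$$K\le K'+c\quad\Longrightarrow\quad c_j(K')\le c_j(K)+c.\tag{2.1}$$

Thus, for fixed slope, $c_j$ is $1$-Lipschitz in the uniform norm. It extends continuously to degenerate admissible Hamiltonians, and (2.1) still holds.

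**Lemma 2.1.**

(a) *If $K$ is nondegenerate, then $c_1(K),\dots,c_{\beta(\sigma)}(K)$ are the actions of pairwise distinct chords.*

(b) *Let $h$ be convex, vanish near $(-\infty,1]$, and equal $\sigma(r-\rho)$ for large $r$, where $\sigma\in(0,\infty)\setminus\mathcal S$. Then $-C_0\le c_j(h(r))\le\sigma\rho+C_0$.*

*Proof.* (a) By (F1), when $a$ crosses a value, the rank of $HF^{<a}(K)\to HW$ increases by at most the number of chords with that action.

(b) The function $r$ is constant along each chord of $h(r)$. The action of the chord differs by at most $C_0$ from $rh'(r)-h(r)$. By convexity, this quantity lies in $[0,\sigma\rho]$. Apply (a) to nondegenerate perturbations and pass to the limit. ∎

### 2.2. Proof of Theorem 3

We may assume $\Gamma>0$. Fix $\varepsilon>0$. Choose a smooth convex function $h$ with $h(r)=0$ for $r\le R+\varepsilon$ and $h(r)=r-R-2\varepsilon$ for $r\ge R+3\varepsilon$.

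**Step 1. A family of targets.** Let $U=L_1\cap\{r<R+4\varepsilon\}$. Choose a smooth function $\zeta\ge0$ on $L_1$ that is positive exactly on $U$. Choose functions $u_1=1,u_2,\dots,u_d$ on $L_1$ whose differentials span every cotangent space. For $b\in\mathbb R^d$, put $f_b=\zeta\sum b_iu_i$. The linear map $b\mapsto d_yf_b$ is onto $T_y^*L_1$ if $y\in U$, and is zero if $y\notin U$.

Using a Weinstein neighbourhood of $L_1$, extend $f_b$ to a compactly supported function on $\widehat W$, linear in $b$ and constant along the cotangent fibres near $L_1$. Let $\psi_b^s$ be its Hamiltonian flow. For $b$ in a small closed ball $\mathbb B$ about $0$, the Lagrangian $L^b=\psi_b^{-1}(L_1)$ is the graph of $\pm df_b$. Hence the map

$$\Psi:\mathbb B\times L_1\to\widehat W,\qquad\Psi(b,y)=\psi_b^{-1}(y),$$

is a submersion on $\mathbb B\times U$, and $\Psi(b,y)=y$ for $y\notin U$. Shrink $\mathbb B$ so that, for $b\in\mathbb B$ and $|s|\le1$,

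$$|f_b|\le1,\qquad |r\circ\psi_b^s-r|\le\varepsilon,\qquad\psi_b^s(W)\subset\{G=0\}.\tag{2.2}$$

Fix a Riemannian metric on $\widehat W$. There is a constant $C_1$ such that every compact $n$-dimensional submanifold $Y'\subset W_R$, possibly with boundary, satisfies

$$\int_{\mathbb B}\#(Y'\cap L^b)\,db\le C_1\operatorname{vol}_n(Y').\tag{2.3}$$

Indeed, $\Psi^{-1}(W_R)$ is a compact subset of $\mathbb B\times U$. Cover it by finitely many charts in which $\Psi$ is a projection. This gives $\operatorname{vol}_d\Psi^{-1}(Y')\le C_1\operatorname{vol}_nY'$. Now apply the area formula to the projection $\Psi^{-1}(Y')\to\mathbb B$.

**Step 2. Writing the target into the Hamiltonian.** Fix a slope $T\notin\mathcal S$ with $\beta(T)\geq1$. For $t\ge0$ and $b\in\mathbb B$, set

$$E_t=tG+Th(r),\qquad K_{t,b}(s,x)=f_b(x)+E_t(\psi_b^{-s}x).$$

The Hamiltonian $K_{t,b}$ is admissible of slope $T$ and generates $\psi_b^s\circ\varphi^s_{E_t}$. Its chords therefore correspond to the points $x_0\in L_0$ with $\varphi^1_{E_t}(x_0)\in L^b$. The flow of $E_t$ preserves $G$ and $W_R$. Its time-one map equals $\varphi_G^t$ on $W_R$. Outside $W_R$ it preserves $r$.

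Suppose that $\varphi^1_{E_t}(x_0)=\Psi(b,y)$ with $x_0\in L_0$. Then $y\in U$. Otherwise the trajectory would lie in $\{r\ge R+4\varepsilon\}$ and would give a Reeb chord of length $T$.

It follows that all chords lie in a compact set independent of $t$ and $b$, and that $\Psi$ is transverse to $\varphi^1_{E_t}(L_0)$. Nondegeneracy of $K_{t,b}$ is thus an open condition on $(t,b)$. By Sard's theorem, for each $t$ it holds for almost every $b$. By Fubini's theorem, for almost every $b$ it holds for almost every $t$. Fix such a $b$.

**Step 3. The sandwich.** By (2.2), we have $Th(r-\varepsilon)\le K_{0,b}+1$. So (2.1) and Lemma 2.1(b) give

$$c_j(K_{0,b})\le(R+3\varepsilon)T+C_0+1.\tag{2.4}$$

Also by (2.2), $K_{t,b}\le1$ on $W$. Hence $K_{t,b}\le h_+(r)+2$ for a sufficiently steep function $h_+$ as in Lemma 2.1(b). The resulting bound does not depend on $h_+$:

$$c_j(K_{t,b})\ge-C_0-2\qquad\text{for all }t\ge0.\tag{2.5}$$

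**Step 4. Many chords start in $W_R$.** Put $Y=L_0\cap W_R$, and define

$$\gamma(t)=\sum_{j=1}^{\beta(T)}c_j(K_{t,b}),\qquad N(t,b)=\#\big(\varphi_G^t(Y)\cap L^b\big).$$

The function $\gamma$ is Lipschitz. The number $N(t,b)$ counts the chords of $K_{t,b}$ that start in $W_R$.

Let $t>0$ be such that $\gamma'(t)$ exists and $K_{t,b}$ is nondegenerate. For $t'$ near $t$, the chords of $K_{t',b}$ form finitely many smooth branches $x_i^{t'}$, with actions $a_i(t')$. Chords are critical points of the action, so

$$a_i'(t)=-\int_0^1G\big(\psi_b^{-s}x_i^t(s)\big)\,ds=-G\big(x_i^t(0)\big).$$

By Lemma 2.1(a), $\gamma(t')=\sum_{i\in I(t')}a_i(t')$ for a set $I(t')$ of $\beta(T)$ indices. Along some sequence $t'\to t$ with $t'\ne t$, this set is a fixed set $I$. By continuity, also $\gamma(t)=\sum_{i\in I}a_i(t)$. Since $G\ge0$, and $G=1$ outside $W_R$, we obtain

$$-\gamma'(t)=\sum_{i\in I}G\big(x_i^t(0)\big)\ge\beta(T)-N(t,b).$$

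Let $T'=(R+3\varepsilon)T+2C_0+4$. By (2.4) and (2.5), $\gamma(0)-\gamma(T')\le\beta(T)(T'-1)$. Integrating over $[0,T']$ therefore gives

$$\int_0^{T'}N(t,b)\,dt\ge\beta(T).$$

**Step 5. Entropy.** Integrate over $b$ and use (2.3):

$$\operatorname{vol}(\mathbb B)\,\beta(T)\le C_1\int_0^{T'}\operatorname{vol}_n(\varphi_G^tY)\,dt.$$

Here $\mathbb B$ and $C_1$ do not depend on $T$. The flow of $G$ is the identity outside $W_R$, so it extends to the double of $W_{R+1}$, which is a closed manifold. Yomdin's theorem [Y] bounds the exponential growth rate of $\operatorname{vol}_n(\varphi_G^tY)$ by $h_{\rm top}(\varphi_G^1|_{W_R})$. Letting $T\to\infty$, we obtain

$$\Gamma\le(R+3\varepsilon)\,h_{\rm top}(\varphi_G^1|_{W_R}).$$

Letting $\varepsilon\to0$ proves the inequality.

Finally, let $H$ be proper. Choose $\kappa:\mathbb R\to[0,1]$ that vanishes near $H(W)$ and equals $1$ outside a compact interval. Apply the inequality to $G=\kappa\circ H$. By the variational principle, $\varphi_G^1$ has an ergodic measure of positive entropy. This measure is carried by one level $H^{-1}(e)$, on which $\varphi_G^1=\varphi_H^{\kappa'(e)}$. So the flow of $H$ has positive entropy on that level. ∎

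## 3. Entropy is carried by the flat locus

### 3.1. Initial forms

For $z\in M$, let $\mathcal K_z$ be the field of fractions of the ring of formal power series at $z$. Every fraction on $M$ has a Taylor expansion in $\mathcal K_z$.

For a nonzero series $A$, let $\nu_z(A)$ be its order, and let $\operatorname{in}_zA$ be its lowest homogeneous term. The latter is a polynomial on $T_zM$. Put

$$\nu_z(A/B)=\nu_z(A)-\nu_z(B),\qquad\operatorname{in}_z(A/B)=\frac{\operatorname{in}_zA}{\operatorname{in}_zB},\qquad\nu_z(0)=\infty.$$

For an $m$-form with coefficients in $\mathcal K_z$, put $\nu_z(\sum f_I\,dx_I)=m+\min_I\nu_z(f_I)$. These definitions do not depend on coordinates, and $\nu_z(df)\ge\nu_z(f)$.

For nonzero $f_1,\dots,f_m\in\mathcal K_z$, define

$$\delta_z(f)=\nu_z(df_1\wedge\dots\wedge df_m)-\sum_i\nu_z(f_i)\ge0.$$

In coordinates, $\bigwedge df_i$ equals $\bigwedge d(\operatorname{in}_zf_i)$ up to terms of order greater than $\sum\nu_z(f_i)$. Hence $\delta_z(f)=0$ if and only if $\bigwedge d(\operatorname{in}_zf_i)\neq0$. By the Jacobian criterion, this means that the initial forms are algebraically independent.

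**Lemma 3.1** (Ziglin [Z]). *Suppose that $df_1\wedge\dots\wedge df_m\ne0$ over $\mathcal K_z$. Then there are real polynomials $P_1,\dots,P_m$ such that the elements $P_j(f)$ are nonzero and have algebraically independent initial forms.*

*Proof.* We argue by induction on $m$, the case $m=0$ being empty. Write $u_i=\operatorname{in}_zf_i$. By the inductive hypothesis we may assume that $u_1,\dots,u_{m-1}$ are independent. The required substitution multiplies $\bigwedge df_i$ by a nonzero Jacobian, so $\delta_z(f)$ remains finite.

Suppose that $\delta_z(f)>0$. Choose a nonzero polynomial $P(y_1,\dots,y_m)$ with $P(u)=0$ and of least degree in $y_m$. This degree is positive. Give $y_i$ the weight $\nu_z(f_i)$. Each weighted homogeneous part of $P$ vanishes at $u$, so we may take $P$ homogeneous of some weight $w$. Minimality gives $\partial_mP(u)\ne0$. Therefore

$$\nu_z(P(f))>w,\qquad\nu_z(\partial_mP(f))=w-\nu_z(f_m).$$

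Replace $f_m$ by $P(f)$. This multiplies $\bigwedge df_i$ by $\partial_mP(f)\ne0$; in particular $P(f)\ne0$. It changes $\delta_z$ by $w-\nu_z(P(f))<0$. After finitely many such steps, $\delta_z=0$. ∎

### 3.2. An entropy bound along a compact set

Embed $M$ in some $\mathbb R^N$ and use the induced metric. For a compact set $S\subset M$ and $z\in S$, define

$$\tau_z=\bigcap\{\ker d_zu:\ u\in C^\infty(M),\ u=0\text{ on }S\}.$$

By using cutoff functions, one sees that $\tau_z$ depends only on the germ of $S$ at $z$. The union of the $\tau_z$ is closed in $TM|_S$. It is preserved by the derivative of any diffeomorphism that preserves $S$.

The next lemma is a crude form of Ruelle's inequality [R] that uses only these tangent spaces.

**Lemma 3.2.** *Let $\psi$ be a diffeomorphism with $\psi(S)=S$, and let $\mu$ be an invariant probability measure on $S$. Put $L(z)=1+\|D_z\psi|_{\tau_z}\|$. Then*

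$$h_\mu(\psi)\le N\int\log\big(2+\sqrt N\,L(z)\big)\,d\mu(z).$$

*Proof.* The function $L$ is upper semicontinuous, hence Borel. Suppose that $x_i\ne y_i$ in $S$ both tend to $z$, and that $(x_i-y_i)/|x_i-y_i|\to v$. Taking difference quotients shows that $v\in\tau_z$ and that

$$\frac{|\psi x_i-\psi y_i|}{|x_i-y_i|}\to|D_z\psi\,v|.$$

So $\psi|_S$ is $L(z)$-Lipschitz on some neighbourhood of $z$ in $S$.

Let $\mathcal Q_k$ be the partition of $S$ by half-open dyadic cubes of side $2^{-k}$. Let $n_k(z)$ be the number of cells that meet the image under $\psi$ of the cell containing $z$. Then

$$h_\mu(\psi,\mathcal Q_k)\le H_\mu(\psi^{-1}\mathcal Q_k\mid\mathcal Q_k)\le\int\log n_k\,d\mu.$$

The $n_k$ are uniformly bounded, because $\psi|_S$ is Lipschitz. For each $z$, we have $n_k(z)\le(2+\sqrt N\,L(z))^N$ once $k$ is large. Since $h_\mu(\psi,\mathcal Q_k)\to h_\mu(\psi)$, the reverse Fatou lemma finishes the proof. ∎

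### 3.3. Proof of Theorem 4

A point $z$ lies outside $\operatorname{Fl}(F)$ exactly when $\bigwedge dF_i\ne0$ over $\mathcal K_z$. The isomorphism $\varphi^*:\mathcal K_{\varphi z}\to\mathcal K_z$ preserves orders and takes the expansion of $F_i$ at $\varphi z$ to its expansion at $z$. So $\operatorname{Fl}(F)$ is invariant.

By the variational principle, it suffices to prove that $h_\mu(\varphi)=0$ for each ergodic probability measure $\mu$ on $X$ with $\mu(\operatorname{Fl}(F))=0$. Fix such a measure. Let $S=\operatorname{supp}\mu$, with tangent spaces $\tau_z$ as above.

**Step 1. One Ziglin substitution works almost everywhere.** For integers $d\ge0$ and $k$, consider

$$V_{d,k}(z)=\{P\in\mathbb R[y_1,\dots,y_m]:\ \deg P\le d,\ \nu_z(P(F))\ge k\}.$$

The last condition says that all derivatives of order less than $k+d\,\nu_z(B)$ of the smooth function $B^dP(F)$ vanish at $z$. Thus $V_{d,k}(z)$ is a linear subspace of a fixed finite-dimensional space, and it is a Borel function of $z$. It is $\varphi$-invariant, so it is almost everywhere constant. The finite number $\nu_z(\bigwedge dF_i)$ is almost everywhere constant for the same reason.

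There are only countably many pairs $(d,k)$. So there is an invariant set $Z\subset S$ of full measure on which $\nu_z(\bigwedge dF_i)$ is finite and constant, and on which $\nu_z(P(F))$ is constant for *every* polynomial $P$.

Apply Lemma 3.1 at one point of $Z$, and put $I_j=P_j(F)$. We have $\bigwedge dI_j=J(F)\bigwedge dF_i$, where $J$ is the Jacobian polynomial of $(P_1,\dots,P_m)$. Hence $\delta_z(I)$ is constant on $Z$, and so it is zero there. Thus, for every $z\in Z$, the rational functions

$$g_{j,z}=\operatorname{in}_zI_j\qquad(j=1,\dots,m)$$

on $T_zM$ are algebraically independent. They satisfy $g_{j,\varphi z}\circ D_z\varphi=g_{j,z}$. Write $g_z=(g_{1,z},\dots,g_{m,z})$, and write $I_j=C_j/B'$, where $C_j$ is smooth and $B'$ is a power of $B$.

**Step 2. For $z\in Z$, the kernel of $d_\xi g_z$ is isotropic for all $\xi$ in an open dense subset of $T_zM$.** Use a Darboux chart to identify a neighbourhood of $z$ with a neighbourhood of $0$ in $T_zM$. Take $\xi$ such that $(\operatorname{in}_zB)(\xi)\ne0$ and $d_\xi g_z$ has rank $m$. These conditions are open and dense.

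For small $t>0$ we have $B(t\xi)\ne0$. By Taylor's formula, $t^{-\nu_z(I_j)}I_j(t\,\cdot)$ converges to $g_{j,z}$ in $C^1$ near $\xi$ as $t\to0$. Hence $d_{t\xi}I$ has rank $m$ for small $t$, and its kernel converges to $\ker d_\xi g_z$.

Since $I$ is a function of $F$, the map $d_{t\xi}F$ also has rank $m$ and has the same kernel. This kernel is isotropic because $F$ is complete. Its limit is therefore isotropic too.

**Step 3. The Lyapunov vector field preserves $g_z$.** We use the two-sided Oseledets theorem [Ar]. At almost every $z$ it gives an invariant splitting $T_zM=\bigoplus E_z^\chi$ with these properties as $\ell\to\pm\infty$:

- $|D\varphi^\ell v|=e^{\chi\ell+o(|\ell|)}$, uniformly over unit vectors $v\in E_z^\chi$;
- the projections of the splitting at $\varphi^\ell z$ have norm $e^{o(|\ell|)}$;
- a vector with $|D\varphi^\ell v|\le e^{\chi\ell+o(|\ell|)}$ in both time directions lies in $E_z^\chi$.

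The same holds for any measurable linear cocycle over $(\varphi,\mu)$ that is bounded and has bounded inverse.

Let $\Lambda_z$ be the linear map that acts on $E_z^\chi$ as multiplication by $\chi$. Let $\partial_\Lambda$ denote differentiation along the vector field $\xi\mapsto\Lambda_z\xi$. We claim that

$$\partial_\Lambda g_{j,z}=0\quad\text{for almost every }z.\tag{3.1}$$

Fix $j$. Choose integers $k,k'$ such that $\nu_z(C_j)=k$ and $\nu_z(B')=k'$ on a set of positive measure. Let $\mathcal E_z$ be the space of pairs $(a,b)$ of homogeneous polynomials on $T_zM$ of degrees $k$ and $k'$. Composition with $(D_z\varphi)^{-1}$ makes $\mathcal E$ a linear cocycle.

Choose linear coordinates $\xi_i$ on $T_zM$ with $\xi_i\circ\Lambda_z=\chi_i\xi_i$. A monomial $\xi^\alpha$ of weight $w=\sum\alpha_i\chi_i$ satisfies

$$\partial_\Lambda\xi^\alpha=w\,\xi^\alpha,\qquad\|\xi^\alpha\circ(D_z\varphi^\ell)^{-1}\|\le e^{-w\ell+o(|\ell|)}.$$

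The monomials form a basis. It follows that the Oseledets space of $\mathcal E_z$ with exponent $-w$ is exactly the $w$-eigenspace of $\partial_\Lambda$.

Now consider the subspaces

$$\mathcal N_z=\{(a,b)\in\mathcal E_z:\ a=b\,g_{j,z}\}.$$

They form an invariant Borel family. On a set of positive measure, $\mathcal N_z$ contains $(\operatorname{in}_zC_j,\operatorname{in}_zB')$. By ergodicity, $\mathcal N_z$ has constant positive dimension almost everywhere.

Apply the Oseledets theorem to $\mathcal N$. Almost every $\mathcal N_z$ contains a nonzero pair $(a,b)$ with a two-sided Lyapunov exponent. This pair lies in an Oseledets space of $\mathcal E_z$. Hence $\partial_\Lambda a=wa$ and $\partial_\Lambda b=wb$ with the same $w$. Necessarily $b\ne0$, and $g_{j,z}=a/b$. This proves (3.1).

**Step 4. Translations along $\tau_z$ preserve $g_z$ on a set of positive measure.** Let $C$ be one of the smooth functions $C_1,\dots,C_m,B'$. The function $z\mapsto\nu_z(C)$ is upper semicontinuous. It is finite on $Z$, which is dense in $S$. So in any nonempty relatively open subset of $S$, the points where it takes its least value form a nonempty relatively open set.

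Apply this to the $m+1$ functions in turn. We obtain a nonempty relatively open set $O\subset S$, contained in a chart, on which all their orders are finite and constant. Since $S=\operatorname{supp}\mu$, we have $\mu(O)>0$.

Suppose that $C$ has order $k\ge1$ on $O$. Then every derivative $\partial^\alpha C$ with $|\alpha|=k-1$ vanishes on $O$. By the definition of $\tau_z$, we get $\partial_v\partial^\alpha C(z)=0$ for all $z\in O$ and $v\in\tau_z$. This says that $\partial_v(\operatorname{in}_zC)=0$. The same conclusion is trivial if $k=0$. Therefore

$$\partial_vg_{j,z}=0\qquad(z\in O\cap Z,\ v\in\tau_z).\tag{3.2}$$

**Step 5. Conclusion.** Take $z\in O\cap Z$ at which (3.1) holds for all $j$, and let $v\in\tau_z$. For $\xi$ as in Step 2, both $v$ and $\Lambda_z\xi$ lie in the isotropic space $\ker d_\xi g_z$. Hence $\omega(v,\Lambda_z\xi)=0$. By continuity this holds for every $\xi$.

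Invariance of $\omega$ gives $\omega(E_z^\chi,E_z^{\chi'})=0$ unless $\chi+\chi'=0$. Thus

$$\omega(\Lambda_zv,\xi)=-\omega(v,\Lambda_z\xi)=0\quad\text{for all }\xi,$$

and so $\Lambda_zv=0$. We have shown that $\tau_z\subset E_z^0$. In particular,

$$\frac1\ell\log^+\|D_z\varphi^\ell|_{\tau_z}\|\to0\qquad(\ell\to+\infty).$$

The set of $z\in S$ with this last property is Borel, invariant, and of positive measure. So it has full measure. Lemma 3.2 for $\psi=\varphi^\ell$ and dominated convergence now give $\ell\,h_\mu(\varphi)=h_\mu(\varphi^\ell)=o(\ell)$. Hence $h_\mu(\varphi)=0$. ∎

## 4. Rational integrals have empty flat locus

We first check that an integral with poles is preserved by the flow, even along trajectories that cross $\{B=0\}$. For polynomial integrals this is immediate.

**Lemma 4.1.** *Let $H$ have a complete flow $\varphi^t$, and let the fraction $A/B$ be an integral of $H$. Then $(A\circ\varphi^t)\,B=A\,(B\circ\varphi^t)$ for all $t$.*

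*Proof.* Put $b(t,z)=B(\varphi^tz)$, with $z$ in a chart. Suppose that $b(\cdot,z)$ is flat at some time $t$. Since $B$ is nowhere flat, there is a multi-index $\alpha$ such that $\partial_z^\alpha b(\cdot,z)$ is not flat at $t$. Take $|\alpha|$ minimal; then $|\alpha|\geq1$. For suitable $i$ and $j$, the function $u=\partial_t^j\partial_z^{\alpha-e_i}b$ satisfies

$$u=\partial_tu=0,\qquad\partial_{z_i}u\ne0\qquad\text{at }(t,z).$$

So $z$ is a critical value of the projection to $M$ of the hypersurface $\{u=0,\ du\ne0\}$. There are countably many such functions $u$. By Sard's theorem, for almost every $z$ all zeros of $b(\cdot,z)$ have finite order.

For such a $z$ these zeros are isolated. On each interval between them, $A(\varphi^tz)=c\,B(\varphi^tz)$ for a constant $c$. At a zero of order $k$, comparing $k$-th derivatives shows that the constants on its two sides agree. The identity thus holds for almost every $z$, and by continuity for all $z$. ∎

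**Proposition 4.2.** *Let $Q$ be connected and let $H:T^*Q\to\mathbb R$ be proper. Let $F$ be a tuple of integrals as in the definition of rational integrability. Then $\operatorname{Fl}(F)=\emptyset$.*

*Proof.* The function $B$ restricts to a nonzero polynomial on each fibre, so it is indeed nowhere flat. The flow of $H$ is complete because $H$ is proper. By Lemma 4.1 it preserves each $F_i$, and hence it preserves $\operatorname{Fl}(F)$.

In canonical coordinates, each coefficient of $\Omega_F$ is a finite sum $\sum_\alpha c_\alpha(q)p^\alpha$. Suppose that it is flat at $(q_0,p_0)$. Then for every $\gamma$, the polynomial $\sum_\alpha\partial^\gamma c_\alpha(q_0)p^\alpha$ is flat at $p_0$, and hence is zero. So the coefficient is flat at every point of the fibre over $q_0$.

Therefore $\operatorname{Fl}(F)=\pi^{-1}(\Sigma)$ for a closed set $\Sigma\subset Q$, where $\pi:T^*Q\to Q$ is the projection. We have $\Sigma\ne Q$, because $dF$ has rank $m$ somewhere.

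Suppose that $\Sigma\ne\emptyset$. Since $Q$ is connected, $\Sigma$ has a boundary point. In a chart around it, choose a nearby point outside $\Sigma$ and take the largest open ball $\Delta$ about that point that misses $\Sigma$. Then $\partial\Delta$ contains a point $q\in\Sigma$. Let $\eta\ne0$ be a covector at $q$ that annihilates $T_q\partial\Delta$.

By properness, $s\mapsto H(q,s\eta)$ is not constant. So for some $p$ the velocity $\partial_pH(q,p)$ is transverse to $\partial\Delta$. The trajectory through $(q,p)\in\operatorname{Fl}(F)$ then projects into $\Delta$ for small times of one sign. This contradicts the invariance of $\operatorname{Fl}(F)$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** By Lemma 4.1, the map $\varphi_H^1$ preserves the integrals. By Proposition 4.2, their flat locus is empty. Theorem 4, applied to the compact set $X=H^{-1}(e)$, gives part 1.

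For part 2, choose any Riemannian metric on $Q$ and two fibres as in (F3). Theorem 3 and part 1 force $\Gamma=0$.

By (F3) in degree zero, $\beta(\sigma)$ is at least the number of homotopy classes of paths from $q_0$ to $q_1$ that contain a path of length at most $\sigma$. Hence $\pi_1(Q)$ has subexponential growth.

Now let $\pi_1(Q)$ be finite. The universal cover $\widetilde Q$ is closed, and each component of $\mathcal P$ is a path space of $\widetilde Q$. By Gromov's theorem ([G]; see also [P2, Chapter 5]), there is a constant $c$ such that every homology class of degree $j\ge1$ in such a component is represented by paths of length at most $cj$. So, for large $\sigma\notin\mathcal S$,

$$\beta(\sigma)\ge\sum_{1\le j\le\sigma/c}\dim H_j(\Omega\widetilde Q;\mathbb Z/2)\ge\sum_{1\le j\le\sigma/c}\dim H_j(\Omega\widetilde Q;\mathbb Q),$$

where $\Omega\widetilde Q$ is the based loop space. If $\widetilde Q$ were not rationally elliptic, the last sum would grow exponentially [FHT, §33]. This contradicts $\Gamma=0$.

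A closed simply connected rationally elliptic $n$-manifold has nonnegative Euler characteristic and total rational Betti number at most $2^n$ [FHT, §32]. Both bounds pass from $\widetilde Q$ to $Q$. ∎

**Proof of Corollary 2.** Suppose that the geodesic flow is polynomially integrable. By Theorem 1, it has zero entropy and the manifold is rationally elliptic.

Paternain and Petean [PP] proved that the four listed manifolds are the only closed simply connected $5$-manifolds with a smooth metric of zero entropy. A closed simply connected rationally elliptic smooth $4$-manifold has $b_2\le2$. By Freedman's classification, it is homeomorphic to one of the five listed manifolds.

Conversely, all nine manifolds are biquotients of compact Lie groups [DV]. On every such biquotient, the metric induced by a bi-invariant metric has a geodesic flow that is noncommutatively integrable by integrals polynomial in the momenta [BJ2]. ∎

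**Remarks on the hypotheses.** The example of [BT] shows that Theorem 1 fails if the integrals are only smooth in the momenta. It also shows that the flat locus in Theorem 4 can carry positive entropy.

Properness cannot be dropped from part 2 of Theorem 1. On any closed oriented surface, take a Morse function $f$ and its Hamiltonian vector field $V$ for an area form. Then $f(q)$ and $H=\langle p,V(q)\rangle$ form a complete polynomial pair.

For non-analytic metrics we obtain subexponential growth of $\pi_1(Q)$. We do not prove that $\pi_1(Q)$ is virtually abelian, as it is in the analytic case [T].

## References

[AS] A. Abbondandolo, M. Schwarz, *On the Floer homology of cotangent bundles*, Comm. Pure Appl. Math. 59 (2006).

[AbS] M. Abouzaid, P. Seidel, *An open string analogue of Viterbo functoriality*, Geom. Topol. 14 (2010).

[AM] M. R. R. Alves, M. Meiwes, *Dynamically exotic contact spheres in dimensions ≥ 7*, Comment. Math. Helv. 94 (2019); arXiv:1706.06330.

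[Ar] L. Arnold, *Random Dynamical Systems*, Springer, 1998.

[BJ1] A. V. Bolsinov, B. Jovanović, *Integrable geodesic flows on Riemannian manifolds: construction and obstructions*, in Contemporary Geometry and Related Topics, World Scientific, 2004; arXiv:math-ph/0307015.

[BJ2] A. V. Bolsinov, B. Jovanović, *Noncommutative integrability, moment map and geodesic flows*, Ann. Global Anal. Geom. 23 (2003).

[BT] A. V. Bolsinov, I. A. Taimanov, *Integrable geodesic flows with positive topological entropy*, Invent. Math. 140 (2000).

[CJ] X. Chen, X. Jiang, *A proof of the analytic entropy conjecture*, arXiv:2610.14065.

[CGG] E. Çineli, V. L. Ginzburg, B. Z. Gürel, *Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective*, arXiv:2111.03983.

[D] L. Dahinden, *Positive topological entropy of positive contactomorphisms*, arXiv:1807.00162.

[DV] J. DeVito, *The classification of compact simply connected biquotients in dimensions 4 and 5*, Differential Geom. Appl. 34 (2014).

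[FHT] Y. Félix, S. Halperin, J.-C. Thomas, *Rational Homotopy Theory*, Springer, 2001.

[G] M. Gromov, *Homotopical effects of dilatation*, J. Differential Geom. 13 (1978).

[Kol] V. N. Kolokoltsov, *Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities*, Math. USSR-Izv. 21 (1983); Russian original 1982.

[Koz] V. V. Kozlov, *Topological obstructions to the integrability of natural mechanical systems*, Soviet Math. Dokl. 20 (1979).

[KM] B. S. Kruglikov, V. S. Matveev, *Strictly non-proportional geodesically equivalent metrics have $h_{\rm top}(g)=0$*, Ergodic Theory Dynam. Systems 26 (2006); arXiv:math/0410498.

[LLZ] F. Liu, X. Liu, X. Zhang, *Analytic Liouville integrable geodesic flow has zero entropy*, arXiv:2610.16640.

[MS] L. Macarini, F. Schlenk, *Positive topological entropy of Reeb flows on spherizations*, Math. Proc. Cambridge Philos. Soc. 151 (2011).

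[MR] J. J. Morales-Ruiz, J.-P. Ramis, *Galoisian obstructions to integrability of Hamiltonian systems*, Methods Appl. Anal. 8 (2001).

[P1] G. P. Paternain, *On the topology of manifolds with completely integrable geodesic flows*, Ergodic Theory Dynam. Systems 12 (1992); part II, J. Geom. Phys. 13 (1994).

[P2] G. P. Paternain, *Geodesic Flows*, Birkhäuser, 1999.

[PP] G. P. Paternain, J. Petean, *Minimal entropy and collapsing with curvature bounded from below*, Invent. Math. 151 (2003).

[R] D. Ruelle, *An inequality for the entropy of differentiable maps*, Bol. Soc. Brasil. Mat. 9 (1978).

[St] M. Struwe, *Existence of periodic solutions of Hamiltonian systems on almost every energy surface*, Bol. Soc. Brasil. Mat. 20 (1990).

[T] I. A. Taimanov, *Topological obstructions to integrability of geodesic flows on non-simply-connected manifolds*, Math. USSR-Izv. 30 (1988).

[Y] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. 57 (1987).

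[Z] S. L. Ziglin, *Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I*, Funct. Anal. Appl. 16 (1982).
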